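\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[The parabolic no-sign obstacle problem]{Singular points of the parabolic no-sign obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singular set of the free boundary in the problem
$\Delta u-u_t=f\chi_{\{|u|+|Du|>0\}}$, where $f$ is positive and H\"older continuous and no sign is imposed on $u$ or $u_t$. Blowups at singular points are unique and depend continuously on the point, and the singular set lies locally on parabolic $C^1$ or Euclidean $C^2$ graphs. The rescalings converge at the universal rate $1/\log|\log r|$, which is optimal. Moreover, a singular point whose blowup takes a negative value is removable.
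\end{abstract}

\maketitle

\baselineskip=15.8pt
\parskip=3pt

\section{Introduction}
We study the parabolic no-sign obstacle problem
\begin{equation}\label{P}
Hu:=\Delta u-u_t=f\chi_{\Omega}\quad\text{in } Q_1,
\end{equation}
where $\Omega$ is the complement of the coincidence set $\Lambda:=\{u=|Du|=0\}$. Here $D$ is the spatial gradient, $Q_r(X^0)=B_r(x^0)\times(t^0-r^2,t^0]$ and $Q_r=Q_r(0)$. For $X=(x,t)$ we write $|X|=(|x|^2+|t|)^{1/2}$. We fix $\alpha\in(0,1)$ and $M\geq1$, and assume that in $Q_1$
\begin{equation}\label{hyp}
M^{-1}\leq f\leq M,\quad |f(X)-f(Y)|\leq M|X-Y|^\alpha,\quad |D^2u|+|u_t|\leq M.
\end{equation}
The last bound is not a restriction, since solutions belong to $W^{2,1}_\infty$ in smaller cylinders; see \cite{CPS04} for $f\equiv1$ and \cite{ALS13} in general.

A point $X^0\in\Lambda$ is \emph{singular}, and we write $X^0\in\Sigma$, if the rescalings
$$u_{X^0,r}(x,t):=r^{-2}u(x^0+rx,t^0+r^2t)$$
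converge along some sequence $r_j\to0$, locally uniformly in $\R^n\times(-\infty,0]$, to a polynomial
\begin{equation}\label{poly}
p(x,t)=\tfrac12\,x\cdot Ax+mt,\qquad A=A^T,
\end{equation}
with $Hp=f(X^0)$. We call $p$ a blowup at $X^0$. These are the high energy points of Caffarelli, Petrosyan and Shahgholian \cite{CPS04}. The regularity theory for the free boundary $\partial\Omega$ in \cite{CPS04,ALS13} covers the low energy points. At singular points, as far as we know, the uniqueness of the blowup and the structure of $\Sigma$ have remained open for time-dependent solutions unless $u\geq0$. We settle both questions here.

For $p$ as in \eqref{poly} put $|p|=|A|+|m|$, $m^-=\max\{-m,0\}$ and
$$d(p):=\max\{0,\ m,\ -\lambda_{\min}(A)\}.$$
Thus $d(p)=0$ exactly when $p\geq0$ in $\R^n\times(-\infty,0]$. Let
$$\cP:=\{p\text{ of the form \eqref{poly}}:\ Hp=1\},\qquad \cP^+:=\{p\in\cP:\ d(p)=0\}.$$
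Constants depending only on $n$, $\alpha$ and $M$ are said to be universal. Our main result is as follows.

\begin{theorem}\label{main}
Let $u$ satisfy \eqref{P} and \eqref{hyp}, and let $X^0\in\Sigma\cap Q_{1/2}$. Then $u$ has exactly one blowup $p_{X^0}=\frac12x\cdot A_{X^0}x+m_{X^0}t$ at $X^0$, and for $0<r\leq\frac1{16}$
\begin{equation}\label{rate}
\sup_{Q_1}|u_{X^0,r}-p_{X^0}|\leq C\left(\frac{m_{X^0}^-}{\log|\log r|}+\frac1{|\log r|^{\beta}}\right),
\end{equation}
where $C$ is universal and $\beta>0$ depends only on $n$.
\end{theorem}

Every $p\in\cP$ is itself a solution with $f\equiv1$, so blowups with negative values do occur. The next theorem says that they occur only where the equation does not see the coincidence set.

\begin{theorem}\label{remov}
Let $u$ satisfy \eqref{P} and \eqref{hyp}, and let $X^0\in\Sigma$. If $d(p_{X^0})>0$, then $X^0$ has a neighbourhood $V$ in $Q_1$ with $|\Lambda\cap V|=0$. In particular, $u$ is a classical solution of $Hu=f$ in $V$.
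\end{theorem}

As in \cite{LM15}, a map $\varphi$ defined on a subset of $\R^k\times\R$ is called \emph{parabolically $C^1$} if there are matrices $B_X$ and a modulus of continuity $\sigma$ such that, for all $X,Y$ in its domain,
$$|\varphi(Y)-\varphi(X)-B_X(y-x)|\leq|X-Y|\,\sigma(|X-Y|),\quad |B_X-B_Y|\leq\sigma(|X-Y|).$$

\begin{theorem}\label{struct}
Let $u$ satisfy \eqref{P} and \eqref{hyp}, and let $\omega(r)=1/\log|\log r|$. Then $\Sigma$ is closed in $Q_1$. If $X=(x,t_X)$ and $Y=(y,t_Y)$ belong to $\Sigma\cap Q_{1/2}$ and $0<r:=|X-Y|\leq\frac1{32}$, then
\begin{equation}\label{whit}
|p_X-p_Y|+\frac{|A_X(y-x)|}{r}+\frac{|m_X(t_Y-t_X)|}{r^2}\leq C\omega(r)
\end{equation}
with $C$ universal. If $u_t\geq0$, this holds with $\omega(r)=|\log r|^{-\beta}$. Moreover, at each $X^0\in\Sigma$ at least one of the following cases applies.
\begin{itemize}
\item[(i)] If $A_{X^0}\neq0$, write $x=(x',x'')\in\ker A_{X^0}\times(\ker A_{X^0})^\perp$. Near $X^0$, the set $\Sigma$ lies on a parabolically $C^1$ graph $x''=\varphi(x',t)$.
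\item[(ii)] If $m_{X^0}\neq0$, then near $X^0$ the set $\Sigma$ lies on a $C^2$ graph $t=\tau(x)$.
\end{itemize}
\end{theorem}

The double logarithm in \eqref{rate} cannot be improved.

\begin{proposition}\label{sharp}
For every $n\geq1$ there is a solution with $f\equiv1$, $0\in\Sigma$ and $p_0=-t$, such that
$$\limsup_{r\to0}\ \log|\log r|\,\sup_{Q_1}|u_{0,r}-p_0|>0.$$
\end{proposition}

Theorems \ref{main} and \ref{remov} both rely on the following lemma, which takes the place of the sign condition. It is proved in Section \ref{S3}, independently of Section \ref{S2}. H\"older norms refer to the distance $|X-Y|$.

\begin{lemma}\label{key}
There is $c_0=c_0(n,\alpha)>0$ with the following property. Let $u\in W^{2,1}_\infty(Q_1)$ solve \eqref{P}, let $p\in\cP$, and let $0<\delta\leq\min\{1,d(p)\}$. If
$$\|u-p\|_{L^\infty(Q_1)}+\|f-1\|_{C^\alpha(Q_1)}\leq c_0\delta^{n+2},$$
then $|\Lambda\cap Q_{1/4}|=0$.
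\end{lemma}

\begin{remark}
For $u\geq0$, uniqueness of blowups and the structure of $\Sigma$ were obtained in \cite{BDM06,Bla06,LM15} from parabolic versions of the formulas of Weiss \cite{Wei99} and Monneau \cite{Mon03}. In particular, (i) and (ii) extend a theorem of Lindgren and Monneau \cite{LM15}. Finer results are available when $u$ is also monotone in time \cite{FRS24,MR26,EKM25}. The double logarithm appears in the work of Herrero and Vel\'azquez \cite{HV96} on the one-dimensional supercooled Stefan problem, and Proposition \ref{sharp} is a short proof of the form of this phenomenon that we need. The example is nonnegative, so the power rate stated in Theorem 1.3 of the arXiv version of \cite{LM15} cannot hold in that generality. We do not use that statement.
\end{remark}

\begin{remark}
Time-independent solutions solve the elliptic no-sign obstacle problem. For $f\equiv1$ its planar free boundaries were classified by Sakai \cite{Sak91}. In higher dimensions the singular set was studied by Caffarelli and Shahgholian \cite{CS04}, following \cite{Caf98}; see also \cite[Chapter 7]{PSU12}. Chen, Feng and Li \cite{CFL22} proved uniqueness of blowups for $f\equiv1$, without an explicit rate. In this setting our theorems add that sign-changing blowups are removable in every dimension, and that the blowups are attained, and vary along $\Sigma$, with the modulus $|\log r|^{-\beta}$. For $u\geq0$ such a modulus is due to Colombo, Spolaor and Velichkov \cite{CSV18}; see also Figalli and Serra \cite{FS19}.
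\end{remark}

\section{Proof of Theorem \ref{main}}\label{S2}
When $u\geq0$, every singular blowup is nonnegative and can be used as the comparison polynomial in Monneau's formula. Without the sign condition the formula still holds for nonnegative comparison polynomials, whatever the blowup is; in the elliptic case this was observed in \cite{CFL22}. We apply it first with the polynomial $-t$, and find a scale at which $u$ is close to some $p\in\cP$. If $d(p)$ is small, a second application controls all smaller scales. If it is not, a barrier and Lemma \ref{key} show that the coincidence set is negligible at smaller scales.

Throughout the paper we use the standard fact that
\begin{equation}\label{ae}
D^2u=0\quad\text{and}\quad u_t=0\quad\text{a.e. in }\Lambda.
\end{equation}
Replacing $u$ by $u_{X^0,1/2}/f(X^0)$ and enlarging $M$, we assume in this section that $X^0=0$ and $f(0)=1$. We write $u_r=u_{0,r}$, and fix $p_0\in\cP$ and $r_j\to0$ with $u_{r_j}\to p_0$. The letters $c$ and $C$ denote positive universal constants.

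Let $\zeta\in C_c^\infty(B_{3/4})$ be equal to $1$ in $B_{1/2}$. Put $U=\zeta u$ and $E=\Lambda\cap\{|x|<1/2\}$. Since $u(0)=|Du(0)|=0$, \eqref{hyp} and interpolation give, in $\R^n\times(-1,0]$,
\begin{equation}\label{growth}
|U|\leq C|X|^2,\qquad |DU|\leq C|X|,\qquad |D^2U|+|U_t|\leq C,
\end{equation}
and
\begin{equation}\label{eqU}
HU=1-\chi_E+g,\qquad |g|\leq C|X|^\alpha.
\end{equation}
For $s>0$ let
$$v(y,s)=e^{s}U(e^{-s/2}y,-e^{-s}),$$
and write $\chi$ and $g$ for the functions $\chi_E$ and $g$ in the variables $(y,s)$. Then
\begin{equation}\label{eqv}
v_s=\cL v-1+\chi-g,\qquad \cL:=\Delta-\tfrac12\,y\cdot D+1.
\end{equation}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L^2(\gamma)$, where $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$. We have $\|v(s)\|\leq C$ and $\|g(s)\|\leq Ce^{-\alpha s/2}$. The operator $\cL$ is self-adjoint, and the Hermite polynomials of degree $k$ form its eigenspace with eigenvalue $1-k/2$. For $p\in\cP$ put $\hat p=p(\cdot,-1)$. Then $\cL\hat p=1$ and
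\begin{equation}\label{ker}
\{\hat p:\ p\in\cP\}=1+\ker\cL.
\end{equation}

\begin{lemma}\label{mon}
For every $p\in\cP^+$ and $0<s<s'$,
\begin{equation}\label{monneau}
\|v(s')-\hat p\|^2+2\int_s^{s'}\langle\hat p,\chi\rangle\leq\|v(s)-\hat p\|^2+Ce^{-\alpha s/2}.
\end{equation}
Moreover,
\begin{equation}\label{square}
\int_0^\infty\min_{p\in\cP}\|v(s)-\hat p\|^2\,ds\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Consider the Weiss energy
$$W(s)=\frac12\int\big(|Dv|^2-(v-1)^2\big)\,d\gamma=-\frac12\langle v-1,\cL(v-1)\rangle.$$
By \eqref{ker}, $W=-\frac12\langle v-\hat p,\cL(v-\hat p)\rangle$ for every $p\in\cP$. By \eqref{growth}, $v_s$ and $\cL v$ are bounded in $L^2(\gamma)$, so $W$ is Lipschitz and $W'=-\langle v_s,\cL v-1\rangle$. By \eqref{ae} we have $v_s\chi=0$ a.e. Hence \eqref{eqv} gives
$$W'=-\|v_s\|^2-\langle v_s,g\rangle\leq\tfrac14\|g\|^2\leq Ce^{-\alpha s}.$$
Let $s_j=-2\log r_j$. By \eqref{growth} and dominated convergence, $v(s_j)\to\hat p_0$ in $H^1(\gamma)$, so $W(s_j)\to0$. It follows that $W(s)\geq-Ce^{-\alpha s}$ for all $s>0$.

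Now let $p\in\cP^+$. The set $\cP^+$ is bounded and $v\chi=0$, so
$$\frac12\frac d{ds}\|v-\hat p\|^2=-2W-\langle\hat p,\chi\rangle-\langle v-\hat p,g\rangle\leq-\langle\hat p,\chi\rangle+Ce^{-\alpha s/2}.$$
This proves \eqref{monneau}. The choice $p=-t$, for which $\hat p=1$, gives $\int_0^\infty\|\chi\|^2ds\leq C$.

Let $z_+$ and $z_-$ be the projections of $v-1$ on the positive and the negative spectral subspace of $\cL$, and let $z=z_++z_-$. By \eqref{ker}, the integrand in \eqref{square} is $\|z\|^2$. The nonzero eigenvalues of $\cL$ have modulus at least $1/2$, so
$$\frac12\frac d{ds}\big(\|z_+\|^2-\|z_-\|^2\big)\geq\frac12\|z\|^2-\|z\|\,\|\chi-g\|\geq\frac14\|z\|^2-\|\chi-g\|^2.$$
Since $\|z_\pm\|\leq C$, integration gives \eqref{square}.
\end{proof}

Estimate \eqref{square} gives closeness to $\cP$ at a single time, whereas Lemma \ref{key} requires it in a whole cylinder. The next lemma passes from one to the other. Its proof is a touching argument in the manner of Bony \cite{Bon67}, and uses the following consequence of the parabolic Aleksandrov--Bakelman--Pucci estimate \cite{Tso85}: if $z\in W^{2,1}_\infty$ in a bounded cylinder, $z\leq0$ on the parabolic boundary and $\max z>0$, then
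\begin{equation}\label{abp}
|\{z>0,\ D^2z\leq0,\ z_t\geq0\}|>0.
\end{equation}

\begin{lemma}\label{bar}
For every $K>0$ there is $R_0=R_0(n,\alpha,K)$ such that the following holds. Let $R\geq R_0$, $\eta=e^{-2R^2}$ and $Z=[-3R,3R]^n\times[-1,0]$. Let $u\in W^{2,1}_\infty(Z)$ solve $Hu=f\chi_\Omega$ in $Z$, with $|f-1|\leq\eta$ in $Z$ and $\|f-1\|_{C^\alpha(Q_1)}\leq\eta$. Let $p\in\cP$ have a diagonal matrix $A$, and suppose that
$$|u-p|\leq KR^2\ \text{ in }Z,\qquad |u-p|\leq\eta\ \text{ on }Z\cap\{t=-1\}.$$
If
\begin{equation}\label{big}
d(p)>16\,m^-R^{-2}+e^{-R^2/(4n+8)},
\end{equation}
then $|u-p|\leq e^{-R^2/2}$ in $Q_1$, and $|\Lambda\cap Q_{1/4}|=0$.
\end{lemma}

\begin{proof}
Set
$$w(x,t)=2\eta(t+2)+b(t)\sum_{i=1}^n\cosh(Rx_i),\qquad b(t)=\eta e^{R^2(t+1)}\leq e^{-R^2}.$$
Then $Hw=-2\eta$ and $w_t>0$. On the lateral boundary of $Z$ we have $w\geq\frac12e^{R^2}$. Hence, for large $R$, $|u-p|<w$ on the parabolic boundary of $Z$. In $Q_1$ we have $w\leq4\eta+ne^{-R^2+R}\leq e^{-R^2/2}$. We claim that $|u-p|\leq w$ in $Z$. This gives the first assertion, and the second then follows from Lemma \ref{key} with $\delta=e^{-R^2/(4n+8)}$, because $e^{-R^2/2}+\eta\leq c_0e^{-R^2/4}$ for large $R$.

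Since $H(u-p+w)\leq f-1-2\eta<0$, the maximum principle gives $u\geq p-w$. For the upper bound put $\Phi=p+w$ and $z=u-\Phi$, and suppose that $\max_Zz>0$. For small $\theta>0$, apply \eqref{abp} in the part of $Z$ below the first time at which $\max_xz=\theta$. At almost every point of the set in \eqref{abp} we have $Hu\leq H\Phi=1-2\eta<f$, so almost every such point lies in $\Lambda$. By \eqref{ae}, there is therefore $X_\theta=(x_\theta,t_\theta)\in\Lambda$ with
$$z(X_\theta)>0,\qquad z(\cdot,t_\theta)\leq\theta,\qquad D^2\Phi(X_\theta)\geq0,\qquad\Phi_t(X_\theta)\leq0.$$
Let $X=(x,t)\in\Lambda$ be a limit point of $X_\theta$ as $\theta\to0$. Then $z(X)=0$ and $z(\cdot,t)\leq0$. In particular $X$ is not on the parabolic boundary, and $Dz(X)=0$. As $u$ and $Du$ vanish on $\Lambda$, we obtain
\begin{equation}\label{touch}
\Phi=0,\qquad D\Phi=0,\qquad D^2\Phi\geq0,\qquad\Phi_t\leq0\qquad\text{at }X.
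\end{equation}

The last inequality gives $m<0$. Hence, after relabelling the coordinates, $d:=d(p)=-A_{11}$. Write $y_i=Rx_i$ and $b=b(t)$. From $\Phi_{11}(X)\geq0$ and \eqref{big},
$$e^{-R^2}R^2\cosh y_1\geq d\geq e^{-R^2/12},$$
so $|y_1|\geq R^2/2$ for large $R$. From $D\Phi(X)=0$ we get $A_{ii}x_i^2=-b\,y_i\sinh y_i$ for each $i$. Thus the equation $\Phi(X)=0$ reads
$$b\sum_{i=1}^n\psi(y_i)=mt+2\eta(t+2),\qquad \psi(y):=\tfrac12y\sinh y-\cosh y.$$
The power series of $\psi$ shows that $\psi\geq-1$. Also $\psi(y)\geq\frac14y\sinh y$ for $|y|\geq5$, so $b\,\psi(y_1)\geq\frac14d\,x_1^2\geq\frac1{16}dR^2$. Therefore
$$\tfrac1{16}\,dR^2\leq m^-+4\eta+nb\leq m^-+(n+4)e^{-R^2}.$$
For large $R$ this contradicts \eqref{big}, and the claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S\geq S_0$, where $S_0$ is a large universal constant. Define $R$ and $\beta$ by
$$R^2=\frac{\log S}{6n+6},\qquad\beta=\frac1{(4n+8)(6n+6)},$$
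so that $e^{-R^2/(4n+8)}=S^{-\beta}$. By \eqref{square} there are $s\in[S/2,S]$ and $p=\frac12x\cdot Ax+mt\in\cP$ such that
\begin{equation}\label{good}
\|v(s)-\hat p\|^2\leq C/S=Ce^{-(6n+6)R^2}.
\end{equation}
In particular $|p|\leq C$. We rotate the coordinates so that $A$ is diagonal, and set
$$\rho=e^{-s/2},\qquad\varepsilon=16\,m^-R^{-2}+S^{-\beta}.$$
We will show that
\begin{equation}\label{claim}
\sup_{Q_1}|u_r-p|\leq C\varepsilon\qquad\text{for all }0<r\leq\rho/8.
\end{equation}

\emph{Case 1: $d(p)\leq\varepsilon$.} The polynomial
$$q=\frac{p+d(p)\big(\frac12|x|^2-t\big)}{1+(n+1)d(p)}$$
belongs to $\cP^+$, and $|p-q|\leq C\varepsilon$. By \eqref{good} and \eqref{monneau},
\begin{equation}\label{later}
\|v(s')-\hat q\|\leq C\varepsilon\qquad\text{for all }s'\geq s.
\end{equation}
On $E$ we have $U-q=-q\leq0$. So Kato's inequality and \eqref{eqU} give $H|U-q|\geq-|g|$ in the sense of distributions. Let $r\leq\rho/8$, and define $s'\geq s$ by $e^{-s'}=4r^2$. For $(x,t)\in Q_r$, the heat kernel $G$ satisfies
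$$(2r)^nG(x-2ry,t+4r^2)\leq Ce^{|y|/4}e^{-|y|^2/4}.$$
Hence the comparison principle in $\R^n\times[-4r^2,0]$ yields
$$\sup_{Q_r}|U-q|\leq Cr^2\int|v(y,s')-\hat q(y)|\,e^{|y|/4}\,d\gamma+Cr^{2+\alpha}.$$
Since $r^\alpha\leq e^{-\alpha S/4}\leq\varepsilon$, \eqref{claim} follows from \eqref{later} and the Cauchy--Schwarz inequality.

\emph{Case 2: $d(p)>\varepsilon$.} We check that Lemma \ref{bar} applies to $u_\rho$, whose right hand side is $f_\rho(x,t)=f(\rho x,\rho^2t)$. Condition \eqref{big} is the assumption of this case. Since $\rho\leq e^{-S/4}$, while $\eta=e^{-2R^2}$ is a negative power of $S$, the conditions on $f_\rho$ hold and $\zeta(\rho x)=1$ in $Z$. By \eqref{growth}, $|u_\rho-p|\leq CR^2$ in $Z$. Finally, suppose that $|v(y^0,s)-\hat p(y^0)|>\eta$ for some $y^0\in[-3R,3R]^n$. In $B_1(y^0)$ the gradient of $v(s)-\hat p$ is at most $CR$, and the density of $\gamma$ is at least $ce^{-4nR^2}$. So $|v(s)-\hat p|\geq\eta/2$ in $B_{c\eta/R}(y^0)$, and
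$$\|v(s)-\hat p\|^2\geq c\,\eta^{n+2}R^{-n}e^{-4nR^2}\geq c\,e^{-(6n+5)R^2}.$$
This contradicts \eqref{good} if $S_0$ is large.

Lemma \ref{bar} now gives $|u_\rho-p|\leq e^{-R^2/2}\leq\varepsilon$ and $H(u_\rho-p)=f_\rho-1$ in $Q_{1/4}$. By the Schauder estimates,
$$|D^2(u_\rho-p)|+|\partial_t(u_\rho-p)|\leq C\varepsilon\quad\text{in }Q_{1/8}.$$
As $u_\rho-p$ and its gradient vanish at the origin, $|u_\rho-p|\leq C\varepsilon|X|^2$ in $Q_{1/8}$. This proves \eqref{claim}.

Taking $r=r_j\to0$ in \eqref{claim}, we get $|p_0-p|\leq C\varepsilon$. In particular $m^-\leq m_0^-+C\varepsilon$, where $m_0=\partial_tp_0$. We insert this in the definition of $\varepsilon$ and absorb the term $C\varepsilon R^{-2}$, which is possible for large $S_0$. This gives $\varepsilon\leq C(m_0^-/\log S+S^{-\beta})$. Since $\rho\geq e^{-S/2}$, we conclude from \eqref{claim} that
$$\sup_{Q_1}|u_r-p_0|\leq C\Big(\frac{m_0^-}{\log S}+S^{-\beta}\Big)\qquad\text{for }r=\tfrac18e^{-S/2},\quad S\geq S_0.$$
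This is \eqref{rate} for $r$ below a universal constant, and for the remaining $r$ it suffices to enlarge $C$. By the homogeneity of $p_0$, the whole family $u_r$ converges to $p_0$ locally uniformly in $\R^n\times(-\infty,0]$. Hence the blowup is unique.
\end{proof}

\section{Proof of Lemma \ref{key} and Theorem \ref{remov}}\label{S3}
In \cite{ALS13}, property \eqref{ae} is combined with $L^2$ estimates to show that the density of $\Lambda$ decays when the approximating polynomial is large. Here $d(p)$ may be arbitrarily small, so the size of the singular integral involved is of no help. We use its sign instead. What remains is a commutator, which gains a power of $|\Lambda|$ and allows an iteration of De Giorgi type.

\begin{proof}[Proof of Lemma \ref{key}]
In this proof $C$ depends only on $n$ and $\alpha$. Put $\varepsilon=c_0\delta^{n+2}$. We take $c_0\leq1/2$, so that $1/2\leq f\leq2$. Since $d(p)\geq\delta$, we have $Tp\leq-\delta$, where either $T=\partial_{ee}$ for a unit vector $e$, or $T=-\partial_t$.

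Let $\cK g=T(G*g)$, where $G$ is the heat kernel, extended by zero for $t\leq0$. This operator is a constant multiple of the identity plus a principal value integral with kernel $TG$, and $|TG(X)|\leq C|X|^{-n-2}$. Its Fourier multiplier is
$$-\frac{(\xi\cdot e)^2}{|\xi|^2+i\tau}\qquad\text{or}\qquad-\frac{i\tau}{|\xi|^2+i\tau}.$$
Both are bounded and have nonpositive real part. Hence
\begin{equation}\label{neg}
\int g\,\cK g\leq0\qquad\text{for all real }g\in L^2(\R^{n+1}).
\end{equation}

For $k\geq0$ set $r_k=\frac14+2^{-k-2}$, $\rho_k=\frac12(r_k+r_{k+1})$, and
$$a_k=|\Lambda\cap Q_{r_k}|,\qquad g_k=f\chi_{\Lambda\cap Q_{r_k}}.$$
Multiply the identity $f\chi_\Lambda=f-1-H(u-p)$ by a smooth nonnegative function which equals $1$ in $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_1$. Integration by parts gives $a_0\leq C\varepsilon$. The function $h=u-p-G*g_0$ satisfies $Hh=f-1$ in $Q_{1/2}$ and $\|h\|_{L^1(Q_{1/2})}\leq C\varepsilon$. By the interior Schauder estimates,
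\begin{equation}\label{Th}
|Th|\leq C\varepsilon\quad\text{in }Q_{\rho_0}.
\end{equation}

We show by induction that, if $c_0$ is small,
\begin{equation}\label{ind}
a_k\leq2^{-(n+3)k}a_0\qquad\text{for all }k\geq0.
\end{equation}
Suppose that this holds up to the index $k$. For $j<k$, the function $g_j-g_{j+1}$ vanishes outside $Q_{r_j}\setminus Q_{r_{j+1}}$, and the distance of this set from $Q_{\rho_k}$ is at least $r_{j+1}-\rho_{j+1}=2^{-j-5}$. Therefore
\begin{equation}\label{far}
|\cK(g_0-g_k)|\leq C\sum_{j<k}2^{(n+2)j}a_j\leq C\varepsilon\quad\text{in }Q_{\rho_k}.
\end{equation}
By \eqref{ae}, $Tu=0$ a.e. in $\Lambda$. So \eqref{Th} and \eqref{far} give, for small $c_0$,
\begin{equation}\label{pos}
\cK g_k=-Tp-Th-\cK(g_0-g_k)\geq\delta/2\qquad\text{a.e. in }\Lambda\cap Q_{\rho_k}.
\end{equation}

Choose $\phi:\R^{n+1}\to[0,1]$ with $\phi=1$ in $Q_{r_{k+1}}$, $\phi=0$ in $\{t\leq0\}\setminus Q_{\rho_k}$, and $|\phi(X)-\phi(Y)|\leq C2^k|X-Y|$. A piecewise linear function of $\max\{|x|,|t|^{1/2}\}$ will do. For a.e. $X$,
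\begin{align*}
|\phi\,\cK g_k-\cK(\phi g_k)|(X)&=\Big|\int TG(X-Y)\big(\phi(X)-\phi(Y)\big)g_k(Y)\,dY\Big|\\
&\leq C2^k\int_{\Lambda\cap Q_{r_k}}\frac{dY}{|X-Y|^{n+1}}\leq C2^ka_k^{1/(n+2)}.
\end{align*}
Using \eqref{pos}, and then \eqref{neg} with $g=\phi g_k$, we obtain
$$\frac\delta4\,a_{k+1}\leq\int\phi^2g_k\,\cK g_k\leq\int\phi g_k\big(\phi\,\cK g_k-\cK(\phi g_k)\big)\leq C2^ka_k^{1+1/(n+2)}.$$
By the induction hypothesis, $2^ka_k^{1/(n+2)}\leq a_0^{1/(n+2)}\leq Cc_0^{1/(n+2)}\delta$. Hence $a_{k+1}\leq Cc_0^{1/(n+2)}a_k\leq2^{-(n+3)}a_k$ for small $c_0$. This proves \eqref{ind}, and letting $k\to\infty$ gives $|\Lambda\cap Q_{1/4}|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{remov}]
Dividing $u$ by $f(X^0)$, we may assume that $f(X^0)=1$. Let $p=p_{X^0}$ and $\delta=\min\{1,d(p)\}$. If $t^0=0$, put $\theta=0$. If $t^0<0$, fix $\theta\in(0,1/16)$ with $\theta\|u_t\|_{L^\infty}\leq\frac12c_0\delta^{n+2}$. For small $r$ the function $\tilde u(x,t)=u_{X^0,r}(x,t+\theta)$ solves \eqref{P}, and its right hand side tends to $1$ in $C^\alpha(Q_1)$ as $r\to0$. Moreover,
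$$\sup_{Q_1}|\tilde u-p|\leq\tfrac12c_0\delta^{n+2}+\sup_{Q_1}|u_{X^0,r}-p|.$$
So Lemma \ref{key} applies to $\tilde u$ for some small $r$. It shows that $|\Lambda\cap V|=0$ for $V=Q_{r/4}(x^0,t^0+\theta r^2)$, which is a neighbourhood of $X^0$ in $Q_1$. Thus $Hu=f$ a.e. in $V$, and $u$ is a classical solution there by the Schauder theory.
\end{proof}

\section{Proof of Theorem \ref{struct}}
Since the estimate in Theorem \ref{main} is uniform, we can now argue as for nonnegative solutions \cite{Caf98,LM15}. Besides the classical extension theorem of Whitney we use its parabolic version \cite[Appendix B]{LM15}: a parabolically $C^1$ map on a compact subset of $\R^k\times\R$ extends to a parabolically $C^1$ map on $\R^k\times\R$.

\begin{proof}[Proof of Theorem \ref{struct}]
By \eqref{hyp}, $|p_X|\leq C$. So the right hand side of \eqref{rate} is at most $C\omega(r)$. If $u_t\geq0$, then $m_X^-=0$, and the same is true with $\omega(r)=|\log r|^{-\beta}$.

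Suppose first that $t_Y\leq t_X$. Then $Q_r(Y)\subset Q_{2r}(X)$, and Theorem \ref{main} at $X$ and at $Y$ gives
$$|p_X(\cdot-X)-p_Y(\cdot-Y)|\leq Cr^2\omega(r)\quad\text{in }Q_r(Y).$$
We expand this polynomial at $Y$ and rescale. Since all norms on a finite-dimensional space are equivalent,
$$|p_X-p_Y|\leq C\omega(r),\quad|A_X(y-x)|\leq Cr\omega(r),\quad|p_X(Y-X)|\leq Cr^2\omega(r).$$
The last two bounds give $|m_X(t_Y-t_X)|\leq Cr^2\omega(r)$, and \eqref{whit} follows. By the first bound we may exchange $X$ and $Y$ in \eqref{whit}, so it also holds when $t_Y>t_X$.

The remaining assertions are local. After a translation and a dilation, \eqref{rate} and \eqref{whit} hold near any given point of $Q_1$, for small $r$ and with constants depending on that point. If $X^j\in\Sigma$ and $X^j\to X\in Q_1$, then $p_{X^j}$ converges to a polynomial $p$ with $Hp=f(X)$. Passing to the limit in \eqref{rate}, we see that $u_{X,r}\to p$. Hence $\Sigma$ is closed.

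Fix $X^0\in\Sigma$, and let $\Sigma'$ be the intersection of $\Sigma$ with a small compact neighbourhood of $X^0$. From now on $C$ may depend on $X^0$ and $u$. Since $\operatorname{tr}A_{X^0}-m_{X^0}=f(X^0)>0$, one of the cases (i) and (ii) applies.

In case (i), write the $x''$-component of $A_Xh$ as $A_X'h'+A_X''h''$. The matrix $A''_{X^0}$ is invertible. So by \eqref{whit}, $B_X=-(A_X'')^{-1}A_X'$ is well defined and bounded on $\Sigma'$, and for $X,Y\in\Sigma'$
$$|y''-x''-B_X(y'-x')|\leq Cr\omega(r),\qquad|B_X-B_Y|\leq C\omega(r).$$
If the neighbourhood is small, the first inequality implies $r\leq C|(y'-x',t_Y-t_X)|$. Thus $\Sigma'$ is the graph of a parabolically $C^1$ map of $(x',t)$ over a compact set, and this map extends.

In case (ii), \eqref{whit} gives $|t_Y-t_X|\leq C(|y-x|^2+|t_Y-t_X|)\,\omega(r)$ on $\Sigma'$. If the neighbourhood is small, it follows that
$$|t_Y-t_X|\leq C|y-x|^2\omega(|y-x|).$$
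So $t$ is a function of $x$ on $\Sigma'$. This function satisfies the hypotheses of Whitney's $C^2$ extension theorem, with first and second derivatives equal to zero.
\end{proof}

\section{Proof of Proposition \ref{sharp}}
We use a symmetric nonnegative solution at its extinction time; such solutions are also studied in \cite[Section 9]{EKM25}. Recall that, for $f\equiv1$, every blowup limit of a nonnegative solution at a free boundary point is, for $t\leq0$, either $0$, or $\frac12(x\cdot e)_+^2$ with $|e|=1$, or an element of $\cP^+$; see \cite[Sections 6 and 7]{CPS04} and \cite[Section 3]{LM15}.

\begin{proof}[Proof of Proposition \ref{sharp}]
By adding dummy variables we may assume that $n=1$. Let $u\geq0$ solve the classical problem $Hu=\chi_{\{u>0\}}$ on the line, with a nonzero initial datum which is smooth, compactly supported, even and nonincreasing in $|x|$. By comparison and reflection, $u(\cdot,t)$ keeps the last three properties and vanishes identically after a finite time. After a translation in time and a dilation, $u$ is defined for $t\geq-2$, $u(\cdot,0)\equiv0$, and $u(0,t)>0$ for $t<0$.

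For $t<0$ we have $u_t(0,t)=u_{xx}(0,t)-1\leq-1$, so $u(0,t)\geq-t$. Hence every blowup limit at the origin is nonzero, even and nonincreasing in $|x|$. By the classification above it equals $-t$. Thus $0\in\Sigma$, and $v(y,s)=e^su(e^{-s/2}y,-e^{-s})$ tends to $1$ in $C^1_{loc}(\R)$ as $s\to\infty$.

Let $\ell(s)=(24\log s)^{1/2}$. We claim that $v(\ell(s_j),s_j)=0$ along some sequence $s_j\to\infty$. If not, there is $s_0\geq8$ such that $v>0$ in $\{0\leq y\leq\ell(s),\ s\geq s_0\}$. In this region $z=-v_y\geq0$ solves
$$\mathcal Mz:=z_s-z_{yy}+\tfrac12yz_y-\tfrac12z=0.$$
The function $v(\cdot,s_0)$ is not constant on the interval where it is positive. So the strong maximum principle and Hopf's lemma give $z(y,s_0)\geq2cy$ on $[0,\ell(s_0)]$, for some $c>0$. Consider
$$\underline z(y,s)=y\Big(1+\frac2s-\frac{e^{y^2/8}}{s^2}\Big).$$
Since $(1-y^2/16)e^{y^2/8}\leq e/2<2$, for $y\geq0$ and $s\geq8$ we have
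$$\mathcal M\underline z=\frac y{s^2}\Big(-2+\Big(\frac2s+\frac34-\frac{y^2}{16}\Big)e^{y^2/8}\Big)\leq0.$$
Moreover $\underline z\leq2y$, $\underline z(0,s)=0$ and $\underline z(\ell(s),s)<0$. By comparison, $z\geq c\,\underline z$ in the region. Hence $\liminf_{s\to\infty}z(1,s)\geq c$, which contradicts $v\to1$ in $C^1_{loc}$. This proves the claim.

Let $t_j=-e^{-s_j}$ and $r_j=2\ell(s_j)e^{-s_j/2}$. For large $j$ the point $(r_j/2,t_j)$ lies in $Q_{r_j}$, and $u$ vanishes there. Therefore
$$\sup_{Q_1}|u_{0,r_j}+t|\geq\frac{|t_j|}{r_j^2}=\frac1{96\log s_j}.$$
Since $\log|\log r_j|/\log s_j\to1$, the proposition follows.
\end{proof}

\end{document}
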